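# Semiparametric Efficiency of the Dirichlet Process Mixture Posterior

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Bayesian inference on linear functionals $\int gf$ when the density $f$ carries the Dirichlet process location mixture of normals prior with a random bandwidth. We prove a Bernstein–von Mises theorem for the unmodified posterior. On the line it holds for every compactly supported true distribution and every twice continuously differentiable $g$ of polynomial growth. In dimension $d\le3$, with an inverse gamma prior on the bandwidth, it holds uniformly over Hölder balls of order $s>d/2$ when the truth has light tails and is not extremely smooth. The truth need not have a density. Restrictions of this kind are necessary. The theorem fails at the standard normal distribution, even for a trigonometric polynomial. On the line it can also fail at $s=1/2$, and for the distribution function in the supremum norm. The proof rests on a finite-sample coupling of the posterior with the Bayesian bootstrap, valid for every data set.

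## 1 Introduction

Let $X_1,\dots,X_n$ be i.i.d. observations from a distribution $P_0$ on $\mathbb R^d$, analysed with the model

$$f(x)=f_{G,\sigma}(x)=\int\phi_\sigma(x-\theta)\,dG(\theta),\qquad G\sim \mathrm{DP}(\alpha),\quad \sigma\sim\pi. \tag{1.1}$$

Here $\phi_\sigma$ is the $N(0,\sigma^2I_d)$ density, $\mathrm{DP}(\alpha)$ is the Dirichlet process, and $G$ and $\sigma$ are independent. The parameters of interest are the functionals $P_fg=\int gf$.

Dirichlet process mixtures [12, 5] are the standard tool of Bayesian density estimation. For suitable $\pi$, the posterior of (1.1) recovers a Hölder density at the minimax rate up to logarithms, without knowing its smoothness [7, 10, 17]. The same posterior is routinely used for lower-dimensional summaries.

**Example 1.1 (Expectations).** Moments and expected losses have the form $P_fg$ with smooth $g$. Their uncertainty is reported by computing $P_fg$ for each posterior draw.

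**Example 1.2 (Distribution function).** Credible sets for the distribution function $F$ of $f$ are obtained in the same way.

Such reports are justified by a *Bernstein–von Mises (BvM) theorem*: in $P_0$-probability,

$$\sqrt n\,(P_fg-\mathbb P_ng)\mid X_1,\dots,X_n\ \rightsquigarrow\ N(0,\mathrm{Var}_{P_0}\,g), \tag{1.2}$$

where $\mathbb P_n$ is the empirical measure. The centre $\mathbb P_ng$ is the efficient estimator in the nonparametric model. Contraction rates for $f$ do not imply (1.2), because smoothing may leave a bias larger than $n^{-1/2}$. To our knowledge, whether (1.2) holds under (1.1) has remained open.

We prove (1.2) in Theorem 4.1 and show in Theorems 5.1 and 5.2 that its main restrictions cannot be removed.

### 1.1 Bernstein–von Mises theorems and mixture priors

For the unsmoothed Dirichlet process and the Bayesian bootstrap [16], (1.2) is classical; see [13] and [8, Chapter 12]. For priors on densities, the closest work is by Rivoirard and Rousseau [15] and Castillo and Rousseau [3]. Their general theorems require the prior to be nearly invariant under a shift in the least favourable direction. They verify this for series, histogram and Gaussian process priors, and they show that adaptive priors can violate (1.2). Functional versions for series priors appear in [2, 14].

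For mixture priors, BvM theorems are known for a Euclidean parameter in particular models: regression with symmetric errors [4], and frailty and errors-in-variables models [6]. Yiu et al. [19] obtain valid inference on functionals by correcting the posterior. On the frequentist side, Zhang and Volgushev [20] obtain root-$n$ rates for linear functionals of the mixture maximum likelihood estimator when the mixing distribution has finite support.

The obstacle under (1.1) is that the least favourable path $t\mapsto f\,e^{tg}/P_fe^{tg}$ leaves the family of mixtures with bandwidth $\sigma$. Kuchibhotla, Patra and Sen [11] met a similar obstacle for least squares under a convexity constraint. Their remedy is to replace the inadmissible path by a nearby one inside the model. Perturbations that keep the estimator's own knots give exact score equations, and the least favourable direction is approximated by a function that is affine between those knots.

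We carry this idea over to the posterior, with the atoms of $G$ as the knots. Around each atom we replace $g$ by an affine function. Its two coefficients correspond to changing the weight and the location of that atom, and the posterior handles these changes exactly by conjugacy.

The remainder needs a new argument. In [11] it is controlled by the estimator's global rate of convergence, whereas we assume no rate. We construct a second family of admissible paths, which reduce the bandwidth. We then use the fact that a posterior draw nearly maximizes a penalized likelihood over all mixtures.

### 1.2 Plan of the paper

Section 2 fixes notation. Section 3 contains the finite-sample results, Section 4 the BvM theorem, and Section 5 the counterexamples. Section 6 lists what remains open. The longer proofs are in the supplement, whose sections carry the prefix "S".

## 2 Notation and the posterior

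### 2.1 Preliminaries

Write $g_t=\phi_t*g$, and let $\hat\mu(\omega)=\int e^{i\omega\cdot x}d\mu(x)$. For $0<s\le2$, let $\mathcal C^s$ be the unit ball of bounded $s$-Hölder functions. For $s>1$ this requires a bounded gradient that is Hölder of order $s-1$. Put $\|\mu\|_{\mathcal C^s}=\sup_{g\in\mathcal C^s}|\mu g|$.

The prior is $\Pi$ and the posterior is $\Pi_n$. Throughout, $d\le3$, $n\ge3$, and the following hold.

**(A1)** $\alpha=M\cdot N(0,I_d)$ for some $M>0$.

**(A2)** For some $\kappa\in[d,4)$ and $c,C>0$, the density $\pi$ satisfies $\pi(\sigma)\ge ce^{-C\sigma^{-\kappa}}$ on $(0,2]$, and $\int_0^t\pi\le Ce^{-c/t}$ for $t>0$.

Assumption (A1) is the usual conjugate choice. An inverse gamma prior on $\sigma$ satisfies (A2) with $\kappa=d$, and one on $\sigma^2$ satisfies it with $\kappa=\max(2,d)$. The upper bound in (A2) makes the posterior proper for all data.

We allow $\pi$ to be conditioned on $\sigma\le\bar\sigma$. Unless stated otherwise, $\bar\sigma=\infty$. Constants $c,C$ may change from line to line. In Section 3 they do not depend on $n$, $\bar\sigma$, the data, or the data bound $R$ introduced there.

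### 2.2 Latent atoms

Model (1.1) can be written as $\theta_i\mid G\sim G$ and $X_i\mid\theta_i,\sigma\sim N(\theta_i,\sigma^2I_d)$. We extend $\Pi_n$ to the $\theta_i$, and let $K_n$ be the number of distinct values among them. By conjugacy [8, Chapters 4–5], under $\Pi_n$ we may write

$$G=w_0G'+\sum_{i=1}^nw_i\delta_{\theta_i},\qquad (w_0,\dots,w_n)\sim\mathrm{Dir}(M,1,\dots,1),\quad G'\sim\mathrm{DP}(\alpha), \tag{2.1}$$

where $w$, $G'$ and $(\theta_1,\dots,\theta_n,\sigma)$ are independent. Set $\bar w_i=w_i/(1-w_0)$. Then

$$\mathbb P_n^*=\sum_{i=1}^n\bar w_i\delta_{X_i}$$

is exactly the Bayesian bootstrap, defined on the same probability space as $f$.

## 3 Finite-sample analysis of the posterior

In this section the data $x_1,\dots,x_n$ are arbitrary points of $[-R,R]^d$, with $R\ge1$. Define

$$L(f)=\prod_if(x_i),\qquad L^*(\tau)=\sup_GL(f_{G,\tau}),\qquad m_n=\int L\,d\Pi .$$

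For $0<\tau\le1$, let

$$\Lambda(\tau)^2=\log n+R^2+\log\frac1\tau,\qquad Q(\tau)=\Big(\frac{R\sqrt{\log n}}{\tau}+\log n\Big)^d\Lambda(\tau)^2+\tau^{-\kappa}.$$

The function $Q$ is decreasing, and $Q(2^{-j}\tau)\le C(1+j)2^{j\kappa}Q(\tau)$.

### 3.1 Near-optimality and admissible paths

The first result (proved in Section S.1) says that $Q(\tau)$ bounds the prior cost of any mixture with bandwidth $\tau$. It is a resolvability bound in the sense of Barron [1]. As in [7], the proof discretizes the mixing distribution.

**Proposition 3.1.** *For $0<\tau\le\min(1,\bar\sigma)$, we have $\log m_n\ge\log L^*(\tau)-CQ(\tau)$.*

The event $\mathcal E=\{L(f)\ge m_n/n\}$ satisfies $\Pi_n(\mathcal E^c)\le1/n$, directly from Bayes' formula. On $\mathcal E$,

$$\log L^*(\tau)-\log L(f)\le CQ(\tau)\qquad\text{for all }\tau\le\min(1,\bar\sigma). \tag{3.1}$$

We can therefore compare a draw $f$ with competitors that depend on $f$ itself. Given $(G,\sigma)$ and $\tau\le1$, let $E_f$ denote expectation when

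$$\theta\sim G,\qquad X=\theta+\sigma Z,\qquad Y=X+\tau Z',$$

with $Z,Z'$ independent standard normal vectors.

**Proposition 3.2.** *On $\mathcal E$, for all $\tau\le1$ and all $v=v(\theta,Y)$ of polynomial growth with $E_fe^v<\infty$,*

$$\frac1n\sum_{i=1}^nE_f[v\mid X=x_i]\le\log E_fe^v+\frac{CQ(\sigma\wedge\tau)}n. \tag{3.2}$$

*In particular, for every bounded function $h$,*

$$|(\mathbb P_n-P_f)h_\tau|\le C\|h\|_\infty\sqrt{Q(\sigma\wedge\tau)/n}. \tag{3.3}$$

*Proof.* Tilt the joint law of $(\theta,X,Y)$ by $e^v$. The density of $X$ becomes

$$f_v(x)=f(x)\,E_f[e^v\mid X=x]\,/\,E_fe^v .$$

The tilt does not change the law of $X$ given $(\theta,Y)$, which is normal with covariance $\bar\tau^2I_d$, where $\bar\tau^{-2}=\sigma^{-2}+\tau^{-2}$. Hence $f_v$ is a mixture with bandwidth $\bar\tau$, and $(\sigma\wedge\tau)/\sqrt2\le\bar\tau\le\sigma\wedge\tau$.

Now (3.1) bounds $\log L(f_v)-\log L(f)$, and Jensen's inequality gives (3.2). For (3.3), take $v=t\,h(Y)$, apply Hoeffding's lemma, and optimize over $t\in\mathbb R$. ∎

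The paths $t\mapsto f_{tv}$ play the role of the projected paths in [11].

Since $e^{i\omega\cdot x}=h_\tau(x)$ for $\tau=1/|\omega|$ and $h(x)=e^{1/2}e^{i\omega\cdot x}$, inequality (3.3) gives, on $\mathcal E$,

$$|\hat{\mathbb P}_n(\omega)-\hat f(\omega)|\le C\sqrt{Q(\sigma\wedge|\omega|^{-1})/n},\qquad|\omega|\ge1. \tag{3.4}$$

### 3.2 Coupling with the Bayesian bootstrap

The next theorem (proved in Section S.3) shows that once the bandwidth is small, smooth functionals cannot distinguish the mixture posterior from the Bayesian bootstrap.

**Theorem 3.3.** *Let $\kappa/2<s\le2$, and let $0<\epsilon\le1$ with $\epsilon<s-d/2$. With $Q=Q(\sigma)$ and $\Lambda=\Lambda(\sigma)$, put*

$$b_n(\sigma)=R\,\sigma^s\sqrt Q\,\big(1+\Lambda^2\mathbf 1_{\{Q>n\}}\big)+(R+\sigma\Lambda)^{d/2}\Lambda\,\sigma^\epsilon+n^{-1/2}.$$

*Then, for all $t\ge1$,*

$$\Pi_n\Big(\sigma\le1,\ \sqrt n\,\|P_f-\mathbb P_n^*\|_{\mathcal C^s}>t\,b_n(\sigma)\Big)\le \frac Ct+\frac Cn .$$

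Up to logarithms and powers of $R$, the first term of $b_n$ is $\sigma^{s-\kappa/2}$. This is the origin of the threshold $s>\kappa/2$.

## 4 Semiparametric inference from the posterior

Theorem 3.3 reduces the problem to showing that the posterior selects a small bandwidth. Define

$$\Omega_n=\max\{|\omega|:\ |\omega|\le n^{1/16},\ |\hat P_0(\omega)|\ge n^{-1/4}\},$$

and consider two assumptions on $P_0$.

**(B1)** $\int e^{|x|^a}dP_0(x)<\infty$ for some $a>0$.

**(B2)** $\Omega_n/(\log n)^b\to\infty$ for every $b>0$.

Assumption (B2) asks for a small amount of roughness. It holds if $\sup_{T\le|\omega|\le2T}|\hat P_0(\omega)|\ge T^{-B}$ for some $B$ and all large $T$. This covers the uniform, beta, gamma and Laplace laws and their products.

On the line, one algebraic singularity is enough. Suppose that near a point $x_0$ the density is a smooth function plus $(x-x_0)_+^b$ times a smooth nonvanishing function, with $b>-1$, or the mirror image of this. Take $\psi$ whose Fourier transform is a smooth bump in $(1,2)$. The integral of $\psi(T(x-x_0))$ against $P_0$ then has exact order $T^{-b-1}$, and it is at most a constant times the supremum above.

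### 4.1 Efficiency of the posterior

We say that $\mathrm{BvM}(s)$ holds if the posterior law of $\sqrt n(P_f-\mathbb P_n)$ in $\ell^\infty(\mathcal C^s)$ converges to the law of the $P_0$-Brownian bridge, in the bounded Lipschitz metric and in outer $P_0$-probability. This implies (1.2), jointly for finitely many bounded $s$-Hölder functions.

**Theorem 4.1.** *Assume (A1) and (A2).*

*(a) If $d=1$ and $P_0$ has compact support, then $\mathrm{BvM}(2)$ holds. Moreover, (1.2) holds for every twice continuously differentiable $g$ of polynomial growth.*

*(b) If (B1) and (B2) hold, then $\mathrm{BvM}(s)$ holds for all $s\in(\kappa/2,2]$.*

*(c) If (B1) holds and $s\in(\kappa/2,2]$, then $\mathrm{BvM}(s)$ holds for the prior with $\bar\sigma=(\log n)^{-b}$, provided $b$ is large enough in terms of $s,\kappa,d$ and $a$.*

**Sketch of the proof.** By (3.4), a posterior draw reproduces the empirical characteristic function at frequency $\Omega_n$. Since $|\hat f(\omega)|\le e^{-\sigma^2|\omega|^2/2}$, this forces $\sigma\le\sqrt{2\log n}/\Omega_n$. In case (b), this bound beats every logarithmic factor in $b_n$. In case (a), the Paley–Wiener theorem gives $\sigma\sqrt{\log n}\to0$, which is exactly what $b_n$ requires when $s=2$. Section S.4 gives the details.

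### 4.2 Credible sets

Suppose (1.2) holds and $V=\mathrm{Var}_{P_0}g>0$. The equal-tailed $1-2\gamma$ credible interval for $P_fg$ then has endpoints $\mathbb P_ng\pm z_\gamma\sqrt{V/n}+o_P(n^{-1/2})$, where $z_\gamma$ is the upper normal quantile. It has the correct asymptotic coverage and the efficient length. For compactly supported data on the line, this covers all the moments in Example 1.1.

**Remark 4.2 (Distribution function).** Let $d=\kappa=1$, and let $I$ be a bounded interval. The $L_1(I)$ distance between two distribution functions is at most a constant times the $\|\cdot\|_{\mathcal C^1}$ distance between the measures. Under (B1) and (B2), the BvM theorem for $F$ in Example 1.2 therefore holds in $L_1(I)$.

## 5 Sharpness of the conditions

Parts (a) and (b) of Theorem 4.1 exclude very smooth distributions with unbounded support. The next result (proved in Section S.5) shows that some such exclusion is necessary, however smooth $g$ is.

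**Theorem 5.1.** *Let $d=1$ and $P_0=N(0,1)$. There is a nonconstant real trigonometric polynomial $g$ such that, for every $\delta>0$,*

$$\Pi_n\big(\sqrt n\,(P_fg-P_0g)\le-\delta\big)\to0\quad\text{in probability.}$$

*In particular, (1.2) fails for $g$.*

The smoothness threshold is also exact when $d=\kappa=1$. The proof is in Section S.6. It uses a lacunary construction, as does the counterexample for series priors in [15].

**Theorem 5.2.** *Let $d=\kappa=1$. There are a distribution $P_0$ satisfying (B2), with a continuous density supported on $[-1,1]$, a bounded $\tfrac12$-Hölder function $g$, and integers $n_k\to\infty$ such that*

$$\liminf_kE\,\Pi_{n_k}\big(\sqrt{n_k}\,|P_fg-P_0g|\ge k\big)\ge\tfrac12,\qquad E\,\Pi_{n_k}\big(\sqrt{n_k}\,\|F-F_0\|_\infty\ge k\big)\to1,$$

*where $F_0$ is the distribution function of $P_0$.*

Thus the $L_1$ norm in Remark 4.2 cannot be replaced by the supremum norm.

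## 6 Discussion

The posterior of (1.1) is efficient for smooth functionals when the data push the bandwidth slightly towards zero, or when the prior does so. No correction of the posterior is needed in these cases. It can fail when the truth is itself a very simple mixture.

Several questions are not answered here.

- For analytic densities with unbounded support, we treat the untruncated prior only at the normal law.
- We do not determine when (1.2) holds for $F(x_0)$ at a fixed point.
- We prove sharpness of the threshold $\kappa/2$ only for $d=\kappa=1$.
- Affine approximation at the atoms gains at most a factor $\sigma^2$, which limits the method to $d\le3$. Higher dimensions, and mixtures in which each atom has its own scale, need further ideas.

## References

1. Barron, A. R. (1998). Information-theoretic characterization of Bayes performance and the choice of priors in parametric and nonparametric problems. *Bayesian Statistics 6*.
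2. Castillo, I. and Nickl, R. (2014). On the Bernstein–von Mises phenomenon for nonparametric Bayes procedures. *Ann. Statist.* 42.
3. Castillo, I. and Rousseau, J. (2015). A Bernstein–von Mises theorem for smooth functionals in semiparametric models. *Ann. Statist.* 43.
4. Chae, M., Kim, Y. and Kleijn, B. J. K. (2019). The semi-parametric Bernstein–von Mises theorem for regression models with symmetric errors. *Statist. Sinica* 29.
5. Escobar, M. D. and West, M. (1995). Bayesian density estimation and inference using mixtures. *J. Amer. Statist. Assoc.* 90.
6. Franssen, S., Nguyen, J. and van der Vaart, A. (2024). The Bernstein–von Mises theorem for semiparametric mixtures. Preprint.
7. Ghosal, S. and van der Vaart, A. (2007). Posterior convergence rates of Dirichlet mixtures at smooth densities. *Ann. Statist.* 35.
8. Ghosal, S. and van der Vaart, A. (2017). *Fundamentals of Nonparametric Bayesian Inference*. Cambridge University Press.
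9. Koosis, P. (1988). *The Logarithmic Integral I*. Cambridge University Press.
10. Kruijer, W., Rousseau, J. and van der Vaart, A. (2010). Adaptive Bayesian density estimation with location-scale mixtures. *Electron. J. Stat.* 4.
11. Kuchibhotla, A. K., Patra, R. K. and Sen, B. Semiparametric efficiency in convexity constrained single index model. arXiv:1708.00145.
12. Lo, A. Y. (1984). On a class of Bayesian nonparametric estimates: I. Density estimates. *Ann. Statist.* 12.
13. Lo, A. Y. (1987). A large sample study of the Bayesian bootstrap. *Ann. Statist.* 15.
14. Ray, K. (2017). Adaptive Bernstein–von Mises theorems in Gaussian white noise. *Ann. Statist.* 45.
15. Rivoirard, V. and Rousseau, J. (2012). Bernstein–von Mises theorem for linear functionals of the density. *Ann. Statist.* 40.
16. Rubin, D. B. (1981). The Bayesian bootstrap. *Ann. Statist.* 9.
17. Shen, W., Tokdar, S. T. and Ghosal, S. (2013). Adaptive Bayesian multivariate density estimation with Dirichlet mixtures. *Biometrika* 100.
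18. van der Vaart, A. and Wellner, J. A. (1996). *Weak Convergence and Empirical Processes*. Springer.
19. Yiu, A., Fong, E., Holmes, C. and Rousseau, J. (2025). Semiparametric posterior corrections. *J. R. Stat. Soc. B* 87.
20. Zhang, Y. and Volgushev, S. (2026). Adaptivity of the NPMLE to finitely discrete mixing distributions in Gaussian/Poisson mixtures. arXiv:2604.12087.

---

# Supplement

## S.1 Proof of Proposition 3.1

Projecting $\theta$ onto $[-R,R]^d$ brings it closer to every data point. It therefore suffices to bound $m_n$ below in terms of $L(f_{G,\tau})$ for $G$ supported on that cube.

**Discretization.** Put

$$t=\tau/\sqrt2,\qquad\delta=\tau/(2\sqrt{\log n}),\qquad R'=R+4\tau\sqrt{\log n}.$$

Let $\xi_1,\dots,\xi_N$ be the points of $\delta\mathbb Z^d$ in $[-R',R']^d$. Then $N\le C(R\sqrt{\log n}/\tau+\log n)^d$.

By Poisson summation and the Gaussian tail bound,

$$\delta^d\sum_k\phi_a(\xi_k-z)=1+O(1/n)$$

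uniformly in $z\in[-R,R]^d$ and $a\in\{\tau/2,t\}$. We also have the identity

$$\phi_t(x-\xi)\phi_t(\xi-\theta)=\phi_\tau(x-\theta)\,\phi_{\tau/2}\big(\xi-\tfrac{x+\theta}2\big).$$

Hence the weights $p_k=\delta^d\int\phi_t(\xi_k-\theta)\,dG(\theta)$ satisfy

$$\Big(\sum_kp_k\Big)^n\le C,\qquad\prod_i\sum_kp_k\phi_t(x_i-\xi_k)\ge c\,L(f_{G,\tau}). \tag{S.1}$$

**Prior mass.** Let $B_k$ be the cube of side $\eta=c\tau^3/(nR'^2)$ centred at $\xi_k$. For small $c$, these cubes are disjoint and $t+\eta\le\tau$. For $\theta\in B_k$ and $\sigma\in[t,t+\eta]$,

$$\phi_\sigma(x_i-\theta)\ge e^{-C/n}\phi_t(x_i-\xi_k).$$

Moreover $a_k:=\alpha(B_k)\ge e^{-C\Lambda(\tau)^2}$, and $\Pi(t\le\sigma\le t+\eta)\ge e^{-CQ(\tau)}$.

Fix labels $k_1,\dots,k_n$, and let $n_k$ count the occurrences of $k$. Write $(a)_m$ for the rising factorial. The Pólya urn gives

$$\Pi(\theta_i\in B_{k_i}\text{ for all }i)=\frac{\prod_k(a_k)_{n_k}}{(M)_n}\ge e^{-CN\Lambda(\tau)^2}\,\frac{\prod_kn_k!}{n!}\ge c\,e^{-CN\Lambda(\tau)^2}\prod_ip_{k_i}.$$

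The first inequality uses $(a)_m\ge(a/n)\,m!$ for $1\le m\le n$, and $(M)_n\le Cn^Mn!$. The second holds because a single term of the multinomial expansion of $(\sum_k p_k)^n$ is at most $C$.

Finally, $m_n$ is the prior expectation of $\prod_i\phi_\sigma(x_i-\theta_i)$. Restricting to the above events, summing over the labels and using (S.1) proves the claim. ∎

## S.2 Two lemmas on the latent atoms

Here and in Section S.3 the data are fixed, and $E$ denotes posterior expectation.

**Lemma S.1.** *For $\sigma\le1$, every $i$ and every $t>0$,*

$$\Pi_n(|x_i-\theta_i|>\sigma t\mid\sigma)\le\exp\{C\Lambda(\sigma)^2-t^2/2\}.$$

*Consequently $E[|x_i-\theta_i|^2\mid\sigma]\le C\sigma^2\Lambda(\sigma)^2$.*

*Proof.* Given $\sigma$ and the other latent variables, the law of $\theta_i$ is proportional to

$$\phi_\sigma(x_i-\theta)\Big(\alpha+\sum_{j\ne i}\delta_{\theta_j}\Big)(d\theta).$$

The total mass of this measure is at least $M\phi_{\sqrt{1+\sigma^2}}(x_i)\ge ce^{-dR^2/2}$. Its mass on $\{|x_i-\theta|>\sigma t\}$ is at most $(M+n)\sigma^{-d}e^{-t^2/2}$. ∎

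**Lemma S.2.** *$\Pi_n(\sigma\le1,\ K_n>CQ(\sigma))\le C/n$.*

*Proof.* Let $N(G)$ be the number of atoms of $G$ with weight at least $n^{-3}$. By (2.1), outside an event of probability $C/n$ all of $w_1,\dots,w_n$ exceed $n^{-3}$, and then $K_n\le N(G)$.

In the stick-breaking construction, the negative logarithms of the remaining masses form a Poisson process of rate $M$. So under the prior, $N(G)$ is at most one plus a Poisson variable with mean $3M\log n$. This gives $\Pi(N(G)\ge k)\le n^Ce^{-k}$.

Let $\tau=2^{-j}\le\bar\sigma$, with $j\ge1$. If $\sigma\in[\tau,2\tau]$, then $f$ is also a mixture with bandwidth $\tau$. By Proposition 3.1, $L(f)\le L^*(\tau)\le m_ne^{CQ(\tau)}$. Therefore, for large $C'$,

$$\Pi_n\big(\tau\le\sigma\le2\tau,\ N(G)\ge C'Q(\tau)\big)\le e^{-Q(\tau)}\le2^{-j}/n.$$

Summing over $j$ finishes the proof. ∎

## S.3 Proof of Theorem 3.3

We work on $\{\sigma\le1\}$. We bound each term below, uniformly over $g\in\mathcal C^s$, by $Cb_n(\sigma)/\sqrt n$. Each bound holds either in conditional expectation given $\sigma$, or on $\mathcal E\cap\{K_n\le CQ\}$. The theorem then follows from Markov's inequality and Lemma S.2.

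**Step 1: Localization.** Let $R_1=R+C\sigma\Lambda$, with $C$ large. By (2.1) and Lemma S.1, the $P_f$-mass outside $[-R_1,R_1]^d$ has conditional expectation at most $C/n$. We may thus multiply $g$ by a smooth cutoff that equals one on this cube and vanishes at distance one from it.

Fix $r\in(d/2+\epsilon,s)$. After the cutoff, $g$ has Hölder norm at most $C$ and Sobolev norm $\|g\|_{H^r}\le CR_1^{d/2}$.

We will use the following consequence. Suppose a signed measure $\mu$ satisfies $|\hat\mu(\omega)|\le A\min(1,\sigma|\omega|)$. Since $\min(1,\sigma|\omega|)\le(\sigma|\omega|)^\epsilon$ and $2r-2\epsilon>d$,

$$\|\mu\|_{H^{-r}}\le CA\sigma^\epsilon. \tag{S.2}$$

**Step 2: Decomposition.** Put $u=g_\sigma$, so that $P_fu=\int u_\sigma\,dG$. Define the error of the affine approximation at an atom $\theta$ by

$$\rho(\theta,x)=u(x)-u_\sigma(\theta)-\nabla u(\theta)\cdot(x-\theta).$$

Then $P_fg-\mathbb P_n^*g=T_0+T_1+T_2-T_3-T_4-T_5$, where

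$$\begin{aligned}
T_0&=(P_f-\mathbb P_n)(g-u), & T_1&=P_fu-\sum_i\bar w_iu_\sigma(\theta_i),\\
T_2&=\sum_i\big(\bar w_i-\tfrac1n\big)\{u_\sigma(\theta_i)-g(x_i)\}, & T_3&=\frac1n\sum_i\nabla u(\theta_i)\cdot(x_i-\theta_i),\\
T_4&=\frac1n\sum_i\{\rho(\theta_i,x_i)-E_f[\rho\mid X=x_i]\}, & T_5&=\frac1n\sum_iE_f[\rho\mid X=x_i].
\end{aligned}$$

The usual estimates for Gaussian smoothing give

$$\|g-g_t\|_\infty\le Ct^s,\qquad\|\nabla u\|_\infty\le C\sigma^{(s-1)\wedge0},\qquad\|\Delta u\|_\infty\le C\sigma^{s-2}. \tag{S.3}$$

**Step 3: Changing the weights.** By (2.1), $|T_1|\le Cw_0$, and $Ew_0\le M/n$.

Next, $T_2=\sum_i(\bar w_i-1/n)\mu_ig$, where $\mu_i=N(\theta_i,2\sigma^2I_d)-\delta_{x_i}$. Each $\mu_i$ satisfies the hypothesis of (S.2) with $A=C(1+|x_i-\theta_i|/\sigma)$. The weights are independent of the $\mu_i$, and their covariance matrix is bounded by $n^{-2}I_n$. By Lemma S.1,

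$$E\Big[\Big\|\sum_i(\bar w_i-1/n)\mu_i\Big\|_{H^{-r}}^2\,\Big|\,\sigma\Big]\le C\Lambda^2\sigma^{2\epsilon}/n .$$

Hence $E[\sup_g|T_2|\mid\sigma]\le CR_1^{d/2}\Lambda\sigma^\epsilon/\sqrt n$.

The term $T_4$ obeys the same bound. Given $(G,\sigma)$, its summands are independent and centred. The functional $g\mapsto\rho(\theta,x)$ satisfies the hypothesis of (S.2) with $A=C(1+|x-\theta|/\sigma)$.

**Step 4: Moving the atoms.** Condition on $\sigma$ and on the partition induced by the $\theta_i$. Let cluster $j$ have size $n_j$, data mean $\bar x_j$ and atom $\theta_j^*$. The atoms are independent, with

$$\theta_j^*\sim N\Big(\frac{n_j\bar x_j}{n_j+\sigma^2},\ \frac{\sigma^2}{n_j+\sigma^2}I_d\Big),\qquad T_3=\frac1n\sum_jn_j\nabla u(\theta_j^*)\cdot(\bar x_j-\theta_j^*).$$

The gradient of the log density of $\theta_j^*$ is $n_j(\bar x_j-\theta)/\sigma^2-\theta$. Integration by parts shows that the $j$th summand has conditional mean

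$$\sigma^2E\big[\nabla u(\theta_j^*)\cdot\theta_j^*-\Delta u(\theta_j^*)\big].$$

By (S.3), this is at most $CR\sigma^s$ in absolute value. When $K_n\le CQ$ we have $K_n\le C\sqrt{nQ}$, because also $K_n\le n$. So the conditional mean of $T_3$ is at most $CR\sigma^s\sqrt{Q/n}$ in absolute value.

For the centred part, the functional $g\mapsto\nabla u(\theta)\cdot z$ satisfies the hypothesis of (S.2) with $A=C|z|/\sigma$. The conditional second moment of $\bar x_j-\theta_j^*$ is at most $CR^2\sigma^2/n_j$. By independence, the centred part has mean squared $H^{-r}$ norm at most

$$C\sum_j(n_j/n)^2R^2\sigma^{2\epsilon}/n_j=CR^2\sigma^{2\epsilon}/n .$$

Since $R\le\Lambda$, it obeys the bound of Step 3.

**Step 5: Scales below the bandwidth.** Let $\tau_j=2^{-j}\sigma$. Then, with uniform convergence,

$$g-u=\sum_{j\ge1}\phi_{\tau_j}*(g-g_{\sqrt3\tau_j}).$$

On $\mathcal E$, inequalities (3.3) and (S.3) give

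$$|T_0|\le C\sum_{j\ge1}\tau_j^s\sqrt{Q(\tau_j)/n}\le C\sigma^s\sqrt{Q/n}.$$

The series converges because $s>\kappa/2$.

**Step 6: The approximation error at the atoms.** Take $\tau=\sigma$ in Proposition 3.2, and set

$$v(\theta,y)=g(y)-u_\sigma(\theta)-\nabla u(\theta)\cdot(y-\theta).$$

Then $E_f[v\mid\theta,X]=\rho(\theta,X)$ and $E_fv=0$. We also have

$$|v(\theta,y)|\le C\sigma^s(1+|y-\theta|^2/\sigma^2).$$

For $s\le1$ this follows from (S.3) and Hölder continuity. For $s>1$, use Taylor's formula together with $\|\nabla u-\nabla g\|_\infty\le C\sigma^{s-1}$.

Since $Y-\theta\sim N(0,2\sigma^2I_d)$, it follows that $\log E_f\exp(tv/\sigma^s)\le Ct^2$ for $|t|\le c$. If $Q\le n$, apply (3.2) to $tv/\sigma^s$ with $t=\pm c\sqrt{Q/n}$. This yields $|T_5|\le C\sigma^s\sqrt{Q/n}$ on $\mathcal E$.

If $Q>n$, use $|\rho(\theta,x)|\le C\sigma^s(1+|x-\theta|^2/\sigma^2)$ and Lemma S.1 instead. They give

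$$E[\sup_g|T_5|\mid\sigma]\le C\sigma^s\Lambda^2\le C\sigma^s\Lambda^2\sqrt{Q/n}. \qquad ∎$$

## S.4 Proof of Theorem 4.1

We use three published results.

1. The class $\mathcal C^s$ is $P_0$-Donsker if $s>d/2$ and $\sum_jP_0(I_j)^{1/2}<\infty$, where the $I_j$ are the unit cubes of the integer lattice [18, Example 2.10.25]. This holds under (B1).
2. For such a Donsker class, the conditional law of $\sqrt n(\mathbb P_n^*-\mathbb P_n)$ converges in probability to the Brownian bridge [18, Theorem 3.6.13 and Example 3.6.9].
3. If $P_0$ is a compactly supported probability measure on $\mathbb R$, then $\int\log|\hat P_0(\omega)|\,(1+\omega^2)^{-1}d\omega>-\infty$. This is the Paley–Wiener theorem; see [9, Chapter III].

By the first two results and Theorem 3.3, it suffices to find $\sigma_n\to0$ such that $\Pi_n(\sigma>\sigma_n)\to0$ in probability and $\sup_{\sigma\le\sigma_n}b_n(\sigma)\to0$. With probability tending to one, the data lie in $[-R,R]^d$, where $R$ is constant in case (a) and $R=(2\log n)^{1/a}$ otherwise.

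**The bandwidth.** Suppose $\Omega_n\to\infty$, and let $\omega_n$ attain the maximum defining $\Omega_n$. Put $\sigma_n=\sqrt{2\log n}/\Omega_n$.

If a draw in $\mathcal E$ has $\sigma>\sigma_n$, then $|\hat f(\omega_n)|\le1/n$. Since $\Omega_n\le n^{1/16}$ and $\kappa<4$, inequality (3.4) then gives

$$|\hat{\mathbb P}_n(\omega_n)|\le n^{-3/8}(\log n)^C.$$

But $|\hat{\mathbb P}_n(\omega_n)|\ge n^{-1/4}-O_P(n^{-1/2})$. Hence, with probability tending to one, $\Pi_n(\sigma>\sigma_n)\le1/n$.

**Parts (b) and (c).** There are $c,C>0$ such that $b_n(\sigma)\le C(\log n)^C\sigma^c+n^{-1/2}$ for all $\sigma\le1$. In (b), the sequence $\sigma_n$ is eventually smaller than any negative power of $\log n$. In (c), take $\sigma_n=\bar\sigma$ with $b>C/c$.

**Part (a).** We first show that $\Omega_n/\log n\to\infty$. Otherwise, for some $K$ and infinitely many $n$, we have $|\hat P_0|\le n^{-1/4}$ on $(K\log n,2K\log n]$. Each such interval contributes at most $-c/K$ to the integral in result 3. This is impossible, because that integral converges absolutely.

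Thus $\sigma_n\sqrt{\log n}\to0$. Uniformly in $\sigma\le\sigma_n$, we get $\sigma\Lambda\to0$ and

$$\sigma^4Q(\sigma)=(\sigma\Lambda)^2\big(R\sigma\sqrt{\log n}+\sigma^2\log n\big)+\sigma^{4-\kappa}\to0 .$$

If $Q(\sigma)>n$ and $n$ is large, then $\sigma\le n^{-1/5}$. In that case all logarithmic factors are bounded by powers of $\log(1/\sigma)$ and are absorbed by $\sigma^{2-\kappa/2}$. Taking $s=2$ and $\epsilon=1$ gives $\sup_{\sigma\le\sigma_n}b_n(\sigma)\to0$.

Finally, let $g$ have polynomial growth. Choose a smooth compactly supported $\chi$ equal to one on $[-R-1,R+1]$. Then (1.2) holds for $g\chi$. By Lemma S.1, $\max_i|\theta_i-X_i|\le C\sigma\Lambda\to0$ with posterior probability tending to one. Together with (2.1) and $\sigma\sqrt{\log n}\to0$, this gives $P_f|g(1-\chi)|=O_P(1/n)$. ∎

## S.5 Proof of Theorem 5.1

Both counterexamples use the standard remaining-mass argument [8, Section 8.4].

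**Lemma S.3.** *Suppose the data have density $f_0$, possibly depending on $n$, and $m_n\ge e^{-D_n}L(f_0)$ with probability tending to one. If $A_n$ is a nonrandom set of values of $(G,\sigma,\theta_1,\dots,\theta_n)$ with $e^{D_n}\Pi(A_n)\to0$, then $\Pi_n(A_n)\to0$ in probability.*

*Proof.* By Fubini's theorem, $m_n\Pi_n(A_n)/L(f_0)$ has expectation at most $\Pi(A_n)$. ∎

**Step 1: Fourier coefficients.** With probability tending to one, $\max_i|X_i|\le\log n$. Restrict the integral defining $m_n$ to $\theta_i\in[0,n^{-2}]$ for all $i$ and $\sigma\in[1,1+n^{-2}]$. The urn formula of Section S.1 then gives $m_n\ge n^{-C_0}L(\phi_1)$ for some $C_0$.

By Lemma S.3 and (A2), we may assume $\sigma\ge(\log n)^{-2}$. Put $v=1-\sigma^2$ and $\delta_l=e^{l^2/2}\hat f(l)-1$. By (3.4), for each fixed integer $l$ and with posterior probability tending to one,

$$\hat G(l)=e^{-l^2v/2}(1+\delta_l),\qquad|\delta_l|\le n^{-1/2}(\log n)^C. \tag{S.4}$$

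Since $|\hat G(1)|\le1$, we also have $v\ge-4|\delta_1|$.

**Step 2: For some $\varepsilon\in(0,1/4)$, $\Pi_n(v>n^{-\varepsilon})\to0$.** Choose an integer $K$ with $(K-1)/4>C_0$. Fix disjoint closed intervals $I_1,\dots,I_K\subset(0,1)$ of positive length.

For $v\in(0,1]$, let $y(\theta)=(1-\cos\theta)/v$, and let $\nu_v$ be the law of $y(\theta)$ when $\theta\sim N(0,v)$. Let $\nu_0$ be the law of $Z^2/2$. Each $\nu_v$ is determined by its moments and charges the interior of every $I_j$. Its moments are continuous in $v\in[0,1]$.

By compactness and the method of moments, there are $K'\ge K$ and $c>0$ with the following property. Any probability measure whose first $K'$ moments are within $c$ of those of some $\nu_v$ gives mass at least $c$ to each $I_j$.

Take $\varepsilon=1/(5K')$. Let $A_n$ be the event that $v>n^{-\varepsilon}$ and that the first $K'$ moments of $y$ under $G$ are within $n^{-1/4}$ of those of $\nu_v$. These moments are linear in $\hat G(l)$, $|l|\le K'$, with coefficients $O(v^{-K'})$. So for large $n$, the relations (S.4) and $v>n^{-\varepsilon}$ imply $A_n$. By Lemma S.3, it remains to show that $\Pi(A_n)\le Cn^{-(K-1)/4}$.

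Given $\sigma$, put $B_j=y^{-1}(I_j)$ and $W_j=G(B_j)$. Condition further on $\sum_jW_j$, on the normalized restrictions $G_j$ of $G$ to the $B_j$, and on the normalized restriction to the complement of their union.

The moments of orders $0,\dots,K-1$ are then affine in $(W_1,\dots,W_K)$, with matrix $(\int y^l\,dG_j)_{l,j}$. Its entries are bounded by one. Its determinant is an average of Vandermonde determinants of ordered, separated points, so it is bounded away from zero. Thus $A_n$ confines $(W_1,\dots,W_K)$ to a ball of radius $Cn^{-1/4}$, and also requires $W_j\ge c$ for all $j$.

Conditionally, the vector $(W_j/\sum_iW_i)_{j\le K}$ is Dirichlet with parameters $\alpha(B_j)\le M$. Since $\Gamma(a)\asymp1/a$ on $(0,M]$, its density is bounded by a constant wherever all coordinates are at least $c$. This proves the bound on $\Pi(A_n)$.

**Step 3: A one-sided constraint.** Fix an integer $k>1/\varepsilon$. Write $(1-\cos\theta)^k=\sum_{|l|\le k}c_le^{il\theta}$, and set

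$$g(x)=\sum_{|l|\le k}c_le^{l^2/2}e^{ilx}.$$

Then $P_fg-P_0g=\sum_lc_l\delta_l$.

For $v>0$, the entire function $v\mapsto\sum_lc_le^{-l^2v/2}$ equals the expectation of $(1-\cos(\sqrt vZ))^k$. It therefore vanishes to order $k$ at zero. By (S.4),

$$0\le\int(1-\cos\theta)^k\,dG=P_fg-P_0g+O(|v|^k)+O\big(|v|\max_{|l|\le k}|\delta_l|\big).$$

Steps 1 and 2 give $|v|\le n^{-\varepsilon}$, so both error terms are $o(n^{-1/2})$. This proves the first assertion.

If (1.2) held, then $\Pi_n(\sqrt n(P_fg-P_0g)\le-1)$ would be bounded away from zero in probability, because $\sqrt n(\mathbb P_n-P_0)g=O_P(1)$ and $\mathrm{Var}_{P_0}g>0$. So (1.2) fails. ∎

## S.6 Proof of Theorem 5.2

**Step 1: A perturbation.** Let $f_*$ be $\frac34(1-x^2)_+$ plus a smooth function that is supported in $[-\frac12,\frac12]$, has integral zero, and is bounded by $1/8$. Constants may depend on $f_*$.

Fix a nonzero smooth $\chi\ge0$ supported in $[-\frac12,\frac12]$. Put $\lambda=n^{2/5}$, $A=(\log n)^{1/8}$, and

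$$p_n(x)=\frac{A}{\sqrt{n\lambda}}\,\frac d{dx}\{\chi(x)\sin\lambda x\}+\frac{A\lambda}{\sqrt n}\,\chi'(\lambda x).$$

Then $\int p_n=0$, $\|p_n\|_\infty\to0$ and $n\int p_n^2\le CA^2\lambda$. In Steps 2 and 3, the data have density $f_n=f_*+p_n$, and all statements hold with joint data and posterior probability tending to one.

**Step 2: The bandwidth stays large.** By Chebyshev's inequality, $L(f_*)\ge e^{-CA^2\lambda}L(f_n)$.

Since $f_*''\ge-C$ in the sense of distributions, $\phi_\tau*f_*\ge f_*-C\tau^2$. Take a mixing density proportional to $f_*+C'\tau^2\mathbf 1_{[-2,2]}$, with $C'$ large. This shows that $L^*(\tau)\ge e^{-Cn\tau^2}L(f_*)$. With $\tau=n^{-1/3}$, Proposition 3.1 gives

$$m_n\ge e^{-CA^2\lambda}L(f_n).$$

Under the prior, $K_n$ is a sum of independent Bernoulli variables with mean $O(\log n)$. Hence $\Pi(K_n\ge k)\le(C\log n/k)^k$. Lemma S.3 and (A2) now yield

$$K_n\le CA^2\lambda/\log n,\qquad\sigma\ge c/(A^2\lambda).$$

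Suppose $\sigma\le1$. Then $Q(\sigma)\le n$. Apply (3.2) with $\tau=\sigma$ and $v=(Y-\theta)^2/(8\sigma^2)$, and then Markov's inequality. This gives $n^{-1}\sum_i(X_i-\theta_i)^2\le A\sigma^2$.

So half of the data lie in $K_n$ intervals of length $2\sqrt{2A}\,\sigma$. The empirical mass of these intervals is at most $CK_n\sqrt A\,\sigma+O_P(K_n/\sqrt n)$, and $K_n/\sqrt n\to0$. Therefore $\sigma\ge c(\log n)^{11/16}/\lambda$, which is also true when $\sigma>1$. It follows that

$$|\hat f(\omega)|\le n^{-2}\qquad\text{for all }|\omega|\ge\lambda. \tag{S.5}$$

**Step 3: Two biased functionals.** Let $u_1(x)=\lambda^{-1/2}\cos\lambda x$. Let $u_2(x)=\psi(\lambda x)$, where $\psi$ is a real Schwartz function, $\hat\psi$ vanishes on $[-1,1]$, and $\int\psi\chi'\ne0$.

By (S.5) and $\hat f_*(\omega)=O(|\omega|^{-2})$, both $P_fu_j$ and $\int u_jf_*$ are $o(n^{-1/2})$ for $j=1,2$. Direct calculation gives

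$$\int u_1p_n=\frac A{\sqrt n}\Big(\frac12\int\chi+o(1)\Big),\qquad\int u_2p_n=\frac A{\sqrt n}\Big(\int\psi\chi'+o(1)\Big).$$

The total variation of $u_2$ does not depend on $n$. Writing $F_n$ for the distribution function of $f_n$, we conclude that

$$|(P_f-P_{f_n})u_1|\ge cA/\sqrt n,\qquad\|F-F_n\|_\infty\ge cA/\sqrt n. \tag{S.6}$$

**Step 4: Iteration.** At stage $k$, take $f_*=\frac34(1-x^2)_++\sum_{j<k}p_{n_j}$. Starting from $n_0=1$, choose $n_k$ so large that, with $\lambda_k=n_k^{2/5}$:

- (S.6) holds with probability at least $1-1/k$, and $cA\ge2k$;
- $\|p_{n_k}\|_\infty\le2^{-k-3}n_{k-1}^{-2}$;
- $\lambda_k\ge2\lambda_{k-1}$ and $\lambda_k^{-1/2}\le2^{-k}/n_{k-1}$.

Define

$$f_0=\tfrac34(1-x^2)_++\sum_kp_{n_k},\qquad g=\sum_k\varepsilon_k\lambda_k^{-1/2}\cos\lambda_kx,$$

where the signs $\varepsilon_k$ are chosen successively. Since $\max_\pm|a\pm b|\ge|b|$, one choice of $\varepsilon_k$ makes the error of the $k$th partial sum of $g$ at least $2k/\sqrt{n_k}$, with probability at least $(1-1/k)/2$.

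The later terms of $f_0$ change the law of the sample of size $n_k$ by $O(1/n_k)$ in total variation. The later terms of $f_0$ and $g$ change the two errors by $O(1/n_k)$. This proves both assertions.

The lacunary series $g$ is bounded and $\frac12$-Hölder. The density $f_0$ is continuous and equals $\frac34(1-x^2)_+$ near $x=1$. It therefore satisfies (B2), by the discussion following that assumption. ∎
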